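\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Res}{Res}

\title{Unmating rational maps up to Galois conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mating glues two polynomials along their external angles to form a rational map, and so carries Hubbard trees, laminations and core entropy over to rational maps. The critical points of a hyperbolic, postcritically finite mating of degree $d$ split into two families of $d-1$ points with disjoint orbits. This condition is known not to be sufficient. We prove that it is sufficient up to Galois conjugacy, in every degree, outside a proper algebraic subset of moduli space. In fact, a definite proportion of the Galois conjugates of any such map are matings.
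\end{abstract}

\maketitle

\section{Introduction}

A postcritically finite polynomial is determined by a few external angles. From them one computes its Hubbard tree and its core entropy, and the entropy depends continuously on the angle \cite{Ti}. A rational map has no external angles unless it is a \emph{mating}, that is, topologically conjugate to two polynomials whose filled Julia sets are glued at opposite angles \cite{Do1}. It is thus a basic question how much of the moduli space $\M_d$ of rational maps of degree $d\ge 2$ is reached in this way.

We shall consider \emph{centers}, i.e.\ postcritically finite rational maps which are hyperbolic. For such maps there is an obvious necessary condition.

\begin{definition}\label{D:bal}
A center of degree $d$ is \emph{balanced} if its critical points, counted with multiplicity, can be divided into $d-1$ white and $d-1$ black ones, so that no white orbit meets a black orbit.
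\end{definition}

Wittner \cite{Wi} found a balanced quadratic center which is not a mating. On the other hand, centers are algebraic points of $\M_d$ \cite{DH}. The absolute Galois group acts on them, preserving the critical orbit relations but not the topology. Our main result is that, for generic centers, the action removes every obstruction except the obvious one.

\begin{theorem}\label{T:main}
For each $d\ge2$ there exist $\delta>0$ and a proper algebraic subset $Z\subset\M_d$, defined over $\mathbb Q$, such that for every center $f$ outside $Z$ the following are equivalent:
\begin{enumerate}
\item $f$ is balanced;
\item some Galois conjugate of $f$ is a mating;
\item a proportion at least $\delta$ of the Galois conjugates of $f$ are matings.
\end{enumerate}
\end{theorem}

The theorem concerns each individual Galois orbit, and assumes nothing about the lengths of the critical orbits. It says that all Galois invariants of a generic balanced center, such as its field of moduli or its profinite iterated monodromy group, are those of a map described by two Hubbard trees. It also has a consequence which involves no arithmetic.

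\begin{corollary}\label{C:density}
In every degree $d$, consider the centers with $2d-2$ distinct superattracting cycles, of periods $n_1,\dots,n_{2d-2}$. The proportion of matings among them is at least $\delta-o(1)$ as $\min n_i\to\infty$.
\end{corollary}

\subsection{Strategy of proof}
Let $P_f$ denote the postcritical set of $f$. An \emph{equator} is an oriented Jordan curve in $\Ch\setminus P_f$ whose preimage is a single curve, isotopic to it relative to $P_f$ with the same orientation. We shall use the following characterization.

\begin{theorem}[Thurston, Wittner; see {\cite[\S 4]{Me2}}]\label{T:equator}
A center is a mating if and only if it has an equator.
\end{theorem}

The Galois action says nothing about curves. What it does control, by the product formula, is the \emph{energy} of a piece of the postcritical set: this is a sum over all pairs of its points. The proof consists in converting energy bounds into an equator.

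We start from one mating $f_*$ whose Julia set is the sphere. For a nearby center $f$, an equator of $f_*$ is homotopic to its preimage relative to the first few postcritical points. We show that an energy bound at scale $A$ allows one to pass from the first $A$ further points to the first $2A$. Hence energy bounds at all dyadic scales produce an equator (Theorem \ref{T:criterion}). We then verify that:
\begin{enumerate}
\item these bounds hold at all scales on a set of parameters of positive bifurcation measure (Proposition \ref{P:measure});
\item they hold at all large scales for most conjugates of any center (Lemma \ref{L:arith}).
\end{enumerate}
Finitely many scales remain. They define an open set of parameters, which is handled by (1) and the equidistribution of Galois orbits.

\subsection{Remarks}
The opposite problem, of deciding which pairs can be mated, was solved in degree two by Rees, Shishikura and Tan \cite{Re1}, \cite{Sh}, \cite{Ta}; see \cite{Ju} for a recent account. The closest result to ours is by Rees \cite{Re2}. In the one-dimensional slices of $\M_2$ with a periodic critical point, she gives conditions under which all centers with two cycles near a given hyperbolic component are matings. Meyer proved that a postcritically finite map whose Julia set is the sphere has an \emph{iterate} which is a mating (see \cite{Me1}, \cite{Me2}). The centers in Corollary \ref{C:density} are counted in \cite{KR} and \cite{GOV}.

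Working with pairs of postcritical points, in order to avoid the topology of the Hubbard tree, is the idea behind Thurston's entropy algorithm and \cite{Ti}; our use of the pairs is different. The energy estimates build on Baker \cite{Ba} and Favre and Rivera-Letelier \cite{FR}. The rescaling of parameter space near $f_*$ follows Buff and Epstein \cite{BE}. Results related to Proposition \ref{P:measure}, on critical orbits of typical parameters, are in \cite{AGMV} and \cite{DGV}.

Our proof does not determine $Z$ or the best $\delta$, and it does not treat maps with critical points in the Julia set.

\subsection{Notation}
We put $m:=2d-2$ and $\T:=\mathbb R/\mathbb Z$. Distances $[x,y]$ and derivatives are taken in the chordal metric of diameter $1$, and $\omega$ is the normalized area form. The letters $C,c$ denote positive constants which may change from line to line.

Throughout, $f_*$ is a postcritically finite map of degree $d$ without periodic critical points, and $P_*$ is its postcritical set; we shall choose it in Section \ref{S:base}. By expansion of the orbifold metric, there are $r_0>0$ and $\theta<1$ such that for every connected set $K$
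\begin{equation}\label{E:shrink}
\diam f_*^j(K)\le r_0\quad\Longrightarrow\quad\diam K\le C\theta^j.
\end{equation}

\section{The energy of pairs}

Let $F$ be a homogeneous lift of $f$ with $\Res F=1$. For $z\in\Ch$ with lift $W\in\mathbb C^2$, put
$$u_f(z):=\lim_{j} d^{-j}\log\|F^j(W)\|-\log\|W\|.$$
Then $\mu_f=\omega+dd^cu_f$ is the measure of maximal entropy, and its \emph{Green function} is
$$g_f(x,y):=-\log[x,y]+u_f(x)+u_f(y).$$
We recall some standard facts (see \cite{BR}, \cite{FR}). The function $g_f$ is invariant under conjugacy, and $\int g_f(x,\cdot)\,d\mu_f=0$. For a probability measure $\sigma$ with bounded potential, $I_f(\sigma):=\iint g_f\,d\sigma\,d\sigma$ is a positive multiple of the squared $H^{-1}$-norm of $\sigma-\mu_f$. For $f$ near $f_*$, the function $u_f(z)$ is $\alpha$-H\"older in $(f,z)$ for some $\alpha\in(0,1)$; thus a disk of radius $r$ has $\mu_f$-measure at most $Cr^\alpha$.

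\begin{definition}
The \emph{energy} of a finite set $Y\subset\Ch$ is
$$\E_f(Y):=\sum_{x,y\in Y,\ x\ne y}g_f(x,y).$$
\end{definition}

\begin{lemma}\label{L:energy}
Let $f$ be near $f_*$, let $\#Y=N$, and let $0<r\le1/2$. Denote by $\sigma$ the average of the uniform probability measures on the circles of radius $r$ about the points of $Y$. Then
$$N^2I_f(\sigma)+\sum_{x\ne y}\log^+\frac r{[x,y]}\ \le\ \E_f(Y)+CN\log\frac1r+CN^2r^\alpha.$$
In particular, $\E_f(Y)\ge-CN\log N$.
\end{lemma}

\begin{proof}
The average of $-\log[\cdot,y]$ over the circle about $x$ equals $-\log\max\{[x,y],r\}+O(r^2)$. Hence, for $x\neq y$, the double average of $g_f$ over the circles about $x$ and $y$ is at most $g_f(x,y)-\log^+(r/[x,y])+Cr^\alpha$. For $x=y$ it is at most $\log(1/r)+C$. Sum over all pairs. The last claim follows with $r=N^{-1/\alpha}$.
\end{proof}

We now show that an orbit contained in a set of small energy reaches any given disk along a univalent branch.

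\begin{lemma}\label{L:time}
Let $B$ be a small disk whose double $2B$ has closure disjoint from $P_*$, and let $\check B\subset B$ be open and non-empty. There is $\kappa>0$ such that the following holds for $f$ near $f_*$ and all large even $A$.

Suppose that $\#Y\le4mA$ and $\E_f(Y)\le A^{5/4}$. Let $x_j=f^j(x_0)$, $0\le j<A/2$, be distinct points of $Y$, at distance more than $\exp(-A^{2/3})$ from the critical points of $f$. Then there is $a\in[A/4,A/2)$ such that $x_a\in\check B$, and the component of $f^{-a}(B)$ containing $x_0$ maps univalently onto $B$ and has diameter at most $e^{-\kappa A/4}$.
\end{lemma}

\begin{proof}
Let $4\kappa>0$ be the Lyapunov exponent of $\mu_*:=\mu_{f_*}$. It is enough to prove that the conclusion eventually holds along any sequence of data with $f\to f_*$ and $A\to\infty$.

(1) By Lemma \ref{L:energy} with $r=A^{-1/\alpha}$, the sets $Y$ equidistribute to $\mu_*$. Any limit distribution of the orbit segments is $f_*$-invariant and at most $C\mu_*$, so it equals $\mu_*$ by ergodicity. The same is true of their second halves. As $\mu_*$ has full support, $x_a\in\check B$ for at least $c_0A$ values of $a\in[A/4,A/2)$, where $c_0>0$.

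(2) Let $N(\tau)$ be the number of $x_j$ within $e^{-\tau}$ of a given critical point, where $\tau\ge3$. Lemma \ref{L:energy} with $r=\max\{2e^{-\tau/2},A^{-1/\alpha}\}$ gives
$$N(\tau)(N(\tau)-1)\,\tau/2\le CA^{5/4}+CA^2e^{-\alpha\tau/2}.$$
Since $N(\tau)=0$ for $\tau\ge A^{2/3}$, we get
$$\int_{\tau_0}^\infty N(\tau)\,d\tau\le A^{2/3}+CA^{23/24}+CAe^{-\alpha\tau_0/4}.$$
Put $\varphi:=\log|f'|$ and $\varphi_K:=\max\{\varphi,-K\}$. Note that $|f'|$ is comparable to the product of the distances to the critical points. Hence the average of $\varphi_K-\varphi$ along the segment is at most $Ce^{-cK}+o(1)$.

(3) Consider the non-negative function
$$\psi:=(\varphi_K-\varphi)+\Big(3\kappa-\frac1p\sum_{j<p}\varphi_K\circ f^j\Big)^+.$$
The second term is continuous, and for $f=f_*$ its integral against $\mu_*$ tends to $0$ as $p\to\infty$, by the ergodic theorem. By (1) and (2) we can thus fix $K$ and $p$ so that eventually $\sum_{j<A/2}\psi(x_j)<c_0\kappa A/3$. By the maximal inequality, fewer than $c_0A$ values of $a$ violate
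$$\psi(x_{a-1})+\dots+\psi(x_{a-q})\le\kappa q/3\qquad\text{for all }q\le a.$$
Choose $a$ as in (1) with this property. Then, for some $q_0$ independent of $A$,
$$|(f^q)'(x_{a-q})|\ge e^{2\kappa q},\qquad|f'(x_{a-q})|\ge e^{-\kappa q/2}\qquad(q_0\le q\le a).$$

(4) Let $r_q$ be the outer radius, about $x_{a-q}$, of the $q$-th pullback of $B$. For $f$ near $f_*$, the disk $2B$ contains no critical value of $f^{q_0}$. So the pullback of order $q_0$ is univalent, and by Koebe's theorem $r_{q_0}\le C_0/|(f^{q_0})'(x_{a-q_0})|$, with $C_0$ independent of $q_0$.

Put $t_q:=|f'(x_{a-q})|$. If $r_{q-1}/t_q^2$ is small, the next pullback is univalent and $r_q\le(1+Cr_{q-1}/t_q^2)\,r_{q-1}/t_q$. As long as $r_{q-1}\le2C_0/|(f^{q-1})'(x_{a-q+1})|$, we have $r_{q-1}/t_q^2\le Ce^{-\kappa q}$, which is summable. So if $q_0$ is large, univalence and the bound $r_q\le2C_0/|(f^q)'(x_{a-q})|$ persist up to $q=a$.
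\end{proof}

\section{Pulling back homotopies}

Let $f$ be a center whose critical orbits are colored as in Definition \ref{D:bal}. A Jordan curve $\T\to\Ch$ is \emph{colored} if it has the white orbits on its left and the black orbits on its right.

\begin{definition}
A \emph{pullback homotopy} for $f$ is a continuous map $H:\T\times[0,1]\to\Ch$ such that $H(\cdot,0)$ and $H(\cdot,1)$ are colored Jordan curves and $f(H(t,1))=H(dt,0)$.
\end{definition}

Homotopic essential Jordan curves are isotopic. So if a pullback homotopy avoids $P_f$, then $f$ has an equator.

If $H$ avoids the critical values, it has a unique \emph{lift} $H'$, defined by
$$H'(t,0)=H(t,1),\qquad f(H'(t,s))=H(dt,s).$$
The $d$ points $H'(t+j/d,s)$ are distinct for $s=0$, hence for all $s$. Thus $H'(\cdot,1)$ is a Jordan curve, equal to the full preimage of $H(\cdot,1)$. Its left side is the preimage of the left side of $H(\cdot,1)$, so it is colored. Hence $H'$ is again a pullback homotopy.

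If $H$ avoids the critical values of $f^a$, it can be lifted $a$ times. The result $H^{(a)}$ avoids every point whose image under $f^a$ is avoided by $H$, and the points $H^{(a)}(t+j/d^a,s)$ are the $d^a$ distinct preimages of $H(d^at,s)$.

\begin{lemma}\label{L:push}
Let $X$ be a subset of the critical orbits, and let $H$ be a pullback homotopy which avoids at least one point of $X$. Suppose that for each $y\in X$ met by $H$ there are an open topological disk $D_y$ and a closed interval $J_y\subset\T$ with
$$D_y\cap X=\{y\},\qquad H(J_y\times[0,1])\subset D_y,\qquad H^{-1}(y)\subset\operatorname{int}J_y\times[0,1],$$
and that the $D_y$ are pairwise disjoint. Then there is a homotopy with the same ends as $H$, within $\max\diam D_y$ of $H$, which avoids $X$.
\end{lemma}

\begin{proof}
Together with the left sides of its two ends, taken with opposite signs, $H$ forms a $2$-cycle. Each point of $X$ is on the same side of both ends, so $H$ has the same degree over all points of $X$. This degree is zero, since one of them is avoided. Hence the restriction of $H$ to the boundary of $J_y\times[0,1]$ has winding number zero in $D_y\setminus\{y\}$. We can therefore redefine $H$ inside this rectangle with values in $D_y\setminus\{y\}$.
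\end{proof}

The next lemma shows that lifting and correcting never carries us far from where we started.

\begin{lemma}\label{L:track}
Let $\gamma:\T\to\Ch$ be continuous, with $f_*(\gamma(t))=\gamma(dt)$. For each $\eta>0$ there is $\epsilon>0$ with the following property. Let $N\ge1$ be an integer, and let $\mathcal H:\T\times[0,N]\to\Ch$ be continuous, with
$$[\mathcal H(t,s),\gamma(t)]\le\epsilon\ \ (s\le1),\qquad[f_*(\mathcal H(t,s+1)),\mathcal H(dt,s)]\le\epsilon\ \ (s\le N-1).$$
Then $[\mathcal H(t,s),\gamma(t)]<\eta$ for all $t,s$.
\end{lemma}

\begin{proof}
We may assume $3\eta\le r_0$. By \eqref{E:shrink}, there is $q\geq1$ such that a connected set whose image under $f_*^q$ has diameter at most $3\eta$ has diameter at most $\eta/2$.

For $j\le q$, the image of $\mathcal H(t,[j,j+1])$ under $f_*^j$ is within $C_q\epsilon$ of $\gamma(d^jt)$. So these paths are uniformly small as $\epsilon\to0$, and the conclusion holds for $s\le q+1$ with $\eta/2$ in place of $\eta$.

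Suppose it holds for $s\le j$, where $j\ge q$. The image of $\mathcal H(t,[q,j+1])$ under $f_*^q$ is within $C_q\epsilon$ of $\mathcal H(d^qt,[0,j+1-q])$, so its diameter is at most $3\eta$. Hence $\mathcal H(t,[q,j+1])$ has diameter at most $\eta/2$, and the conclusion holds for $s\le j+1$.
\end{proof}

\section{The base map}\label{S:base}

\subsection{A mating with disjoint Hubbard trees}
Let $P(z)=z^d+v$ be a polynomial with strictly preperiodic critical point. Denote by $\Theta$ the set of angles whose rays land on an iterated preimage of its Hubbard tree. Recall that every landing point of two or more rays lies on such a preimage.

\begin{lemma}\label{L:poly}
One can choose $P$ so that $\Theta\cap(-\Theta)=\emptyset$, there are at least three postcritical points, and only one ray lands at each periodic postcritical point.
\end{lemma}

\begin{proof}
Let $Q$ be the unicritical polynomial of external angle $1/6$ if $d=2$, and of angle $\frac1d+\frac1{d-1}$ if $d\ge3$. Each point of its postcritical cycle has a single ray, of non-zero angle. Let $P$ be the tuning by $Q$ of the satellite center of period $3$ with angles $j/(d^3-1)$, $1\le j\le d$ (see \cite{Do2}, \cite{Sc}). Then $P$ has the last two properties.

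Its Hubbard tree lies in the union of the three small Julia sets, which meet at a fixed point. Hence the base $d$ expansion of any $t\in\Theta$ is eventually a concatenation of the words $00j$ (for $0<j<d$) and $010$. So the digit $0$ has frequency $2/3$ in $t$, while the digit $d-1$ has frequency $2/3$ in $-t$.
\end{proof}

The \emph{formal mating} of two polynomials is the branched cover obtained by gluing their planes along the circle at infinity, which we identify with $\T$. A \emph{ray class} is a maximal union of closed rays, any two of which are joined by a finite chain of closed rays.

\begin{theorem}[Rees, Shishikura, Tan \cite{Re1}, \cite{Sh}, \cite{Ta}]
Let $h$ be the formal mating of two unicritical polynomials of degree $d$ with strictly preperiodic critical points, with $\#P_h\ge5$. Suppose no ray class contains a loop or two points of the critical orbits. Then there are a rational map $f_*$ and orientation preserving homeomorphisms $\psi_j$, isotopic relative to $P_h$, with $f_*\psi_{j+1}=\psi_jh$. They converge uniformly to a map $\pi$ whose fibers are the ray classes.
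\end{theorem}

We apply this to two copies of $P$. By Lemma \ref{L:poly}, no ray has both ends on iterated preimages of the Hubbard trees. So a ray class contains no loop, and at most one point of these preimages. This defines $f_*$. We normalize it to have white critical point $0$, black critical point $\infty$, and $f_*(0)=1$. The images $T_+,T_-$ under $\pi$ of the two Hubbard trees are path connected, forward invariant and \emph{disjoint}.

\subsection{Simple points}
We call $z\in\Ch$ \emph{simple} if $\pi^{-1}(z)$ contains only one point of $\T$. If $z$ is simple and not a critical value, its $d$ preimages are simple. The periodic points of $P_*$ are simple, hence so are all points of $P_*$.

Let $N\geq 3$ be the number of white postcritical points. Those other than the critical value have $d(N-1)>N$ preimages. So one preimage $w$ is not postcritical. Choose distinct preimages $z^1,\dots,z^{d-1}$ of $w$, and choose $z^d,\dots,z^m$ in the same way on the black side. These points are simple and not postcritical, and none is a forward iterate of another.

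Put $c_i=0$ for $i<d$ and $c_i=\infty$ for $i\ge d$. Fix $n_0,\ell\geq1$ such that the points $p_i:=f_*^{n_0}(c_i)$ are fixed by $f_*^\ell$. Since $f_*$ is totally ramified over its critical values, the sets $f_*^{-2}(T_\pm)$ are path connected. Join $p_i$ to $z^i$ by a path in one of them, and lift it by $f_*^j$ starting on the cycle of $p_i$. Call $z^i_j$ the other end of the lift. The points $z^i_j$, $j\geq0$, are all distinct, and by \eqref{E:shrink} the diameters of the lifts tend to $0$.

Let $\Sigma_\pm$ be the union of $f_*^{-2}(T_\pm)$ with all lifts of the corresponding color. These are forward invariant continua. They are disjoint, because every point of $\Sigma_\pm$ eventually maps into $T_\pm$.

\begin{lemma}\label{L:gamma}
There is a continuous surjection $\gamma:\T\to\Ch$, with $f_*(\gamma(t))=\gamma(dt)$, under which each $z^i$ has a single preimage. Arbitrarily close to $\gamma$ there is a homotopy $H^*$ avoiding $\Sigma_+\cup\Sigma_-$, with $f_*(H^*(t,1))=H^*(dt,0)$, whose ends are smooth Jordan curves with $\Sigma_+$ on the left and $\Sigma_-$ on the right.
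\end{lemma}

\begin{proof}
Let $E$ be a smooth core curve of the annulus between $\Sigma_+$ and $\Sigma_-$. It separates the two critical values, so $f_*^{-1}(E)$ is a Jordan curve. By invariance it is again a core curve. Take a homotopy between them in the annulus. Its successive lifts avoid $\Sigma_\pm$, and by \eqref{E:shrink} they converge uniformly to a map $\gamma$.

For large $j$, the curve $E$ separates the images under $\psi_j$ of the two Hubbard trees. So it is homotopic to $\psi_j(\T)$ in $\Ch\setminus P_*$. Lifting this homotopy and using \eqref{E:shrink} again, we see that $\gamma$ equals $\pi|_\T$ up to a rotation of $\T$.
\end{proof}

Fix small disks $B^i$ centered at $z^i$, with $\overline{2B^i}\cap P_*=\emptyset$. Since the $z^i_j$ accumulate only on $P_*$, we can arrange that the pullbacks $B^i_j$ of $B^i$ at $z^i_j$ have pairwise disjoint closures, not containing $0$ or $\infty$.

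Since $z^i$ has a single preimage under $\gamma$, there are closed intervals $I_i\subset\T$, concentric disks $\check B^i\Subset B^i$ and $\eta>0$ such that every homotopy $H$ within $\eta$ of $\gamma$ satisfies
\begin{equation}\label{E:single}
H(I_i\times[0,1])\subset B^i,\qquad H^{-1}(\check B^i)\subset\operatorname{int}I_i\times[0,1].
\end{equation}
Let $\epsilon$ be given by Lemma \ref{L:track}. Choose $\epsilon_1<\epsilon/4$ such that, for $f$ near $f_*$, a connected set whose image under $f$ has diameter at most $2\epsilon_1$ has diameter at most $\epsilon/4$. Fix $H^*$ as in Lemma \ref{L:gamma}, within $\epsilon_1$ of $\gamma$.

\subsection{Boxes in parameter space}
Let $\Sp$ be the variety of tuples $\lambda=(f,c_1,\dots,c_m)$, where the $c_i$ list the critical points of $f$ with multiplicity, and $c_1=0$, $c_m=\infty$, $f(0)=1$. We call $c_i$ white if $i<d$, and black otherwise. The map $\Sp\to\M_d$ has finite fibers. The subset $\Sp^\circ$ where the $m$ critical values are distinct is smooth of dimension $m$. It is irreducible, by the irreducibility of Hurwitz spaces (see \cite{LO} for ordered branch points).

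The map $f_*$ defines a point $\lambda_*\in\Sp$, which is also smooth. Indeed, a map near $f_*$ is uniquely a M\"obius map composed with $p/q$, where $p=z^d+\sum a_jz^j$ and $q=1+\sum b_jz^j$, with $0<j<d$. To first order,
$$p'q-pq'=dz^{d-1}+\sum ja_jz^{j-1}+\sum(d-j)b_jz^{d-1+j}.$$
So the M\"obius map and the critical divisor are local coordinates.

Let $\Lambda$ be a small coordinate ball about $\lambda_*$. Continue $p_i$ over $\Lambda$ as a fixed point of $f^\ell$, with multiplier $\rho_i(\lambda)$ and linearizing map $\Psi_{i,\lambda}:\mathbb C\to\Ch$. Write $f^{n_0}(c_i)=\Psi_{i,\lambda}(\xi_i(\lambda))$, with $\xi_i(\lambda_*)=0$. For $k\ge1$ put
$$n:=n_0+k\ell,\qquad\Phi_k:=(\rho_1^k\xi_1,\dots,\rho_m^k\xi_m),$$
so that $f^n(c_i)$ is the image under $\Psi_{i,\lambda}$ of the $i$-th coordinate of $\Phi_k$.

There are no Latt\`es maps near $f_*$, since $\#P_*>4$. By Thurston's rigidity theorem \cite{DH}, $\lambda_*$ is thus an isolated common zero of the $\xi_i$, and we may assume it is the only one in $\overline\Lambda$. Hence, over any fixed ball of $\mathbb C^m$ and for large $k$, the map $\Phi_k$ is proper, of degree independent of $k$. The preimage of the ball shrinks to $\lambda_*$.

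Define $\zeta_i$ by $\Psi_{i,\lambda_*}(\rho_i(\lambda_*)^{-q}\zeta_i)=z^i_{q\ell}$ for all $q\geq0$. Choose a disk $\Delta_i$ about $\zeta_i$ so small that $W^i:=\Psi_{i,\lambda_*}(\overline{\Delta_i})$ lies in $\check B^i$. We also require that $f_*(W^i)$ and all pullbacks $W^i_j$ of $W^i$ at $z^i_j$ stay at a definite distance from the image of $H^*$. Set
$$\Delta:=\Delta_1\times\dots\times\Delta_m,\qquad U_k:=\Phi_k^{-1}(\Delta).$$
As $k\to\infty$, uniformly for $\lambda\in U_k$ and $0\le j\le k\ell$,
\begin{equation}\label{E:early}
\operatorname{dist}\big(f^{n-j}(c_i),W^i_j\big)\to0,
\end{equation}
while the first $n_0$ points of each critical orbit tend to those of $f_*$.

\section{A criterion for matings}

Let $\lambda\in U_k$. We call $f^j(c_i)$ \emph{early} if $j<n$ and \emph{late} if $j\ge n$, and put
$$X_A:=\{f^j(c_i):0\le j\le n+A\},\qquad Y_A:=\{f^j(c_i):n\le j\le n+3A\},$$
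where $i$ ranges from $1$ to $m$. We shall use the following conditions, in which $A$ is a power of $2$.
\begin{itemize}
\item[(I$_A$)] $\E_f(Y_A)<A^{5/4}$.
\item[(II$_A$)] If the orbit of $x\in Y_A$ has more than $A/2$ points, then $[x,y]>\exp(-A^{2/3})$ for all $y\in X_{3A}\setminus\{x\}$.
\item[(II$^*_A$)] $[f^j(c_i),f^{j'}(c_{i'})]>\exp(-A^{2/3})$ whenever $n\le j\le n+3A$, $0\le j'\le n+3A$ and $(i,j)\ne(i',j')$.
\end{itemize}
Note that (II$^*_A$) implies (II$_A$), and that (I$_A$) and (II$^*_A$) together define an open subset of $\Sp^\circ$. We call $\lambda$ a \emph{balanced center} if $f$ is a center and no white orbit meets a black one.

\begin{theorem}\label{T:criterion}
Let $A_1$ be a sufficiently large power of $2$, and let $k$ be sufficiently large in terms of $A_1$. Let $\lambda\in U_k$ be a balanced center which satisfies \textup{(II$^*_{A_1}$)}, as well as \textup{(I$_A$)} and \textup{(II$_A$)} for all $A\ge A_1$. Then $f$ is a mating.
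\end{theorem}

\begin{proof}
(1) We first find a pullback homotopy within $\epsilon$ of $\gamma$ which avoids $X_0$. Let $E:=H^*(\cdot,0)$. By \eqref{E:early}, the points of $X_1$ are at a definite distance from $H^*$ and on the correct side of $E$. Since $\gamma$ is onto, every other postcritical point is within $\epsilon_1$ of $E$. Push thin disjoint fingers of $E$ over those which are not on the correct side. This gives a colored curve $\widetilde E$, and a homotopy from $E$ to $\widetilde E$ which avoids $X_1$ and has tracks of diameter at most $2\epsilon_1$.

The lift of this homotopy by $f$ avoids $X_0$ and has tracks of diameter at most $\epsilon/4$. Moreover, $f^{-1}(E)$ tends to $f_*^{-1}(E)$ as $k\to\infty$. So the concatenation
$$\widetilde E\simeq E\simeq f_*^{-1}(E)\simeq f^{-1}(E)\simeq f^{-1}(\widetilde E)$$
is as required.

(2) We now proceed in stages $A=A_1,2A_1,4A_1,\dots$. At stage $A$ we are given a pullback homotopy $H$ avoiding a set $X$, where $X=X_0$ at the first stage and $X=X_A$ afterwards. We may assume $n\ge A_1$, so that $X$ contains the first $A$ iterates of the critical points. Then $H^{(A)}$ exists, and avoids $f^{-A}(X)$; in particular, it avoids the critical points. We shall move $H^{(A)}$ by at most $Ce^{-cA}$, keeping its ends, so that it avoids $X_{2A}$. The result is the input of the next stage.

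Concatenate the homotopies $H,H^{(1)},\dots,H^{(A-1)}$ of all stages up to the present one. For $A_1$ and $k$ large, the concatenation satisfies the hypotheses of Lemma \ref{L:track}. So each of these homotopies satisfies \eqref{E:single}.

(3) Let $y\in X_{2A}$ with $f^A(y)\notin X$. We claim that there are $i$ and $a\in[1,A]$ such that $f^a(y)\in\check B^i$, and the component $D_y$ of $f^{-a}(B^i)$ containing $y$ maps univalently and has diameter at most $Ce^{-cA}$. We also claim that these disks are pairwise disjoint, and that $D_y\cap X_{2A}=\{y\}$.

Granting this, consider the $d^a$ intervals which form the preimage of $I_i$ under $t\mapsto d^at$. On them, $H^{(A)}$ gives the $d^a$ lifts of $H^{(A-a)}|_{I_i\times[0,1]}$. By univalence, exactly one lift meets $D_y$, and by \eqref{E:single} it is contained in $D_y$. Call its interval $J_y$. Again by \eqref{E:single}, $H^{(A)}$ takes the value $y$ only over the interior of $J_y$. Lemma \ref{L:push} then completes the stage.

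(4) Let us prove the claims when $y$ is late. Since $f^A(y)\notin X$, none of $y,\dots,f^{A-1}(y)$ is critical. Every postcritical cycle contains a critical point, so these $A$ points are distinct. The first $A/2$ of them lie in $Y_A$, and (II$_A$) applies to them. So Lemma \ref{L:time}, with $B=B^1$, provides $D_y$.

As $Ce^{-cA}$ is much smaller than $\exp(-A^{2/3})$, condition (II$_A$) shows that $D_y$ contains no other point of $X_{2A}$. It also shows that $D_y$ misses any disk of diameter $Ce^{-cA}$ containing such a point.

(5) An early $y$ can only occur at the first stage, with $y=f^{n-j}(c_i)$ and $0<j<A_1$. For large $k$, the disk $2B^i$ pulls back univalently by $f^j$ to $y$, and the pullback $D$ of $B^i$ is close to $B^i_j$. By \eqref{E:early}, these finitely many disks $D$ are pairwise disjoint, and each contains only one early point.

If $j\ge A/2$, take $a=j$ and $D_y=D$, which is small by \eqref{E:shrink}. If $j<A/2$, consider $x:=f^n(c_i)$. By (II$^*_{A_1}$) we have $f^A(x)\notin X_0$, so (4) gives a disk $D_x\subset B^i$, with time less than $A/2$. Take for $D_y$ its pullback inside $D$. This proves the claims.

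(6) For $A$ large, $X_{2A}$ contains $P_f$. So $f$ has an equator, and Theorem \ref{T:equator} applies.
\end{proof}

\section{Typical parameters}

Let $T:=\omega+dd^cu_f(z)$ be the Green current on $\Lambda\times\Ch$, or on $\Sp^\circ\times\Ch$. Each $f^j(c_i)$ is a holomorphic function of $\lambda$, and the pullback of $T$ by its graph is $d^jT_i$, where $T_i$ is the bifurcation current of $c_i$. One has $T_i\wedge T_i=0$ (\cite[Proposition 6.9]{DF}, \cite[Theorem 6.1]{Ga1}). The \emph{bifurcation measure} is $\mu_{\rm bif}:=(T_1+\dots+T_m)^m$.

\begin{proposition}\label{P:measure}
If $A_1$ and $k$ are large, the set $G$ of $\lambda\in U_k$ which satisfy \textup{(I$_A$)} and \textup{(II$^*_A$)} for all $A\ge A_1$ has positive bifurcation measure.
\end{proposition}

Fix a non-zero test function $\chi_0\ge0$ on $\Delta$, and put
$$\chi:=\chi_0\circ\Phi_k,\qquad S_i:=d^nT_i,\qquad\nu:=\chi\,S_1\wedge\dots\wedge S_m.$$
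In this section all constants are independent of $k$.

Since $f^n(c_i)\in B^i$, the $S_i$ have uniformly bounded potentials on $U_k$. So does $\beta:=dd^c(|\Phi_k|^2+|\lambda|^2)$. We use the Chern--Levine--Nirenberg inequalities, with cutoff functions pulled back from $\Delta$. They show that any product of $m$ of these currents has bounded mass over the support of $\chi$.

Moreover, the potential of $S_i$ differs by $o(1)$ from the pullback by $\Phi_k$ of a potential of $\Psi_{i,\lambda_*}^*\mu_{f_*}$. By the same inequalities, the mass of $\nu$ tends to
\begin{equation}\label{E:mass}
\deg\Phi_k\cdot\int\chi_0\ d\Big(\bigotimes_i\Psi_{i,\lambda_*}^*\mu_{f_*}\Big)>0.
\end{equation}

Let $x=f^{n+l}(c_i)$ be late, and let $y=f^j(c_{i'})$, where either $i'\ne i$ or $j<n+l$. We define the \emph{gap} $e$ of this pair to be $l$ if $i'\ne i$ or $j\le n$, and $n+l-j$ otherwise.

\begin{lemma}\label{L:mixing}
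For such a pair, and any $\alpha$-H\"older function $\varphi$ on $\Lambda\times\Ch\times\Ch$,
$$\Big|\int\varphi(\lambda,y,x)\,d\nu\Big|\le C\sup_{\lambda,w}\Big|\int\varphi(\lambda,w,\cdot)\,d\mu_f\Big|+C\|\varphi\|_\alpha\,d^{-ce}.$$
\end{lemma}

\begin{proof}
Let $R$ be the product of the $S_{i''}$ with $i''\ne i$, and let $\Gamma(\lambda):=(\lambda,y,x)$. For a $(1,1)$-form $\Omega$ put
$$\mathcal L(\Omega):=d^{-l}\int\chi\,\Gamma^*\Omega\wedge R.$$
We have to estimate $\mathcal L(\varphi T)$, where $T$ is taken in the last variable.

Write $\omega=T-dd^cu$ and integrate by parts, using $S_{i'}\wedge R=0$ for $i'\ne i$. We find that, over the support of $\chi$, the mass of $x^*\omega\wedge R$ is at most $Cd^l$, and that of $(\beta+y^*\omega)\wedge R$ is at most $Cd^{l-e}$. By the Cauchy--Schwarz inequality and integration by parts, it follows that
\begin{enumerate}
\item[(a)] $|\mathcal L(\Omega)|\le C\|\Omega\|_\infty$;
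\item[(b)] $|\mathcal L(\Omega)|\le Cd^{-e/2}\|\Omega\|_\infty$ if $\Omega$ restricts to zero on all fibers $\{(\lambda,w)\}\times\Ch$;
\item[(c)] $|\mathcal L(dd^cv)|\le Cd^{-l}\|v\|_\infty$ and $|\mathcal L(\psi\,dd^cv)|\le C\|\psi\|_{C^2}\|v\|_\infty$.
\end{enumerate}
If a smooth $\Omega$ has integral zero on each fiber, we can solve $dd^cv=\Omega$ along the fibers. Then (b) and (c) give $|\mathcal L(\Omega)|\le Cd^{-e/2}\|\Omega\|_{C^3}$.

Assume $\|\varphi\|_\alpha=1$. Smooth $\varphi$ at scale $r$ and $u$ at scale $r^{3/\alpha}$, obtaining $\tilde\varphi$ and $\tilde u$, and put $\Omega:=\tilde\varphi\,(\omega+dd^c\tilde u)$. By (c), $\mathcal L(\varphi T)=\mathcal L(\Omega)+O(r^\alpha)$. Likewise, the fiber integral $h(\lambda,w)$ of $\Omega$ equals $\int\varphi(\lambda,w,\cdot)\,d\mu_f+O(r^\alpha)$. Apply (a) to $h\omega$, and the previous bound to $\Omega-h\omega$. The total error is $O(r^\alpha+r^{-C}d^{-e/2})$, and it remains to take for $r$ a small power of $d^{-e}$.
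\end{proof}

\begin{lemma}\label{L:close}
For every pair as above and every $s>0$, we have $\nu\{[x,y]\le s\}\le Cs^c$.
\end{lemma}

\begin{proof}
Lemma \ref{L:mixing}, applied to a cutoff of the diagonal, gives the bound $C(s^\alpha+s^{-1}d^{-ce})$. Increasing $s$ if necessary, we obtain $C(s^\alpha+d^{-ce})$ with a smaller $c$.

To remove the last term we enlarge the gap. Let $L\ge2$ be a Lipschitz constant for the maps in $\Lambda$, and let $K$ be the largest integer with $L^{3K}\le s^{-1/2}$. Suppose $[x,y]\le s$, with $s$ small.

If $i'\ne i$, or if $x=f^q(y)$ with $q\ge K$, consider the pair $f^K(x),f^K(y)$. If $i'=i$ and $x=f^q(y)$ with $q<K$, choose a multiple $N$ of $q$ in $[2K,3K]$, and consider the pair $f^N(y),y$. In either case the new pair has gap at least $K$ and distance at most $L^{3K}s\le s^{1/2}$. The first bound, applied to it, gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:measure}]
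The points $f^j(c_i)$ with $n_0\le j\le n-A$ form at most $m\ell$ clusters of diameter $Ce^{-cA}$, one for each $i$ and each residue of $j$ modulo $\ell$. So only $O(A^2)$ pairs need to be checked in (II$^*_A$). By Lemma \ref{L:close}, this condition fails on a set of $\nu$-measure at most $CA^2\exp(-cA^{2/3})$.

Let us turn to (I$_A$). Take $s=A^{-K}$, with $K$ so large that $s^\alpha\le A^{-2}$ and that, outside a set $\mathcal B$ of measure $CA^{-2}$, the $m(3A+1)$ points listed in $Y_A$ are more than $s$ apart. Let $g^s$ be obtained from $g_f$ by replacing $[x,y]$ with $\max\{[x,y],s\}$, and let $\E^s$ be its sum over the pairs of listed points.

The function $g^s$ has H\"older norm $O(1/s)$, supremum $O(\log A)$, and fiber integrals $O(s^\alpha)$. By Lemma \ref{L:mixing}, each pair with gap at least $C\log A$ contributes $O(A^{-2})$ to $\int\E^s\,d\nu$. There are $O(A\log A)$ other pairs. Hence
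$$\int\E^s\,d\nu\le CA\log^2A.$$
We have $\E^s\ge-CA^2$ everywhere, and $\E^s=\E_f(Y_A)\ge-CA\log A$ outside $\mathcal B$. By Markov's inequality, (I$_A$) fails on a set of measure at most $CA^{-1/4}\log^2A$.

Both bounds are summable over the powers of $2$. By \eqref{E:mass}, $\nu(G)>0$ for $A_1$ and $k$ large. Finally, $\nu$ is absolutely continuous with respect to $\mu_{\rm bif}$.
\end{proof}

\section{Application to Galois conjugates}

\subsection{The product formula}
Let $\lambda\in\Sp^\circ$ be a center. Its conjugates $\lambda^\sigma$ are indexed by the embeddings $\sigma$ of $\mathbb Q(\lambda)$ in $\mathbb C$.

\begin{lemma}\label{L:arith}
There is $C$, depending only on $d$, with the following property. If $Y$ consists of $N\ge2$ points of the critical orbits of $f$, then the proportion of $\sigma$ with $\E_{f^\sigma}(Y^\sigma)\ge t$ is at most $CN\log N/t$, for every $t>0$.
\end{lemma}

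\begin{proof}
Centers have bounded height in $\M_d$ \cite{BIJL}. So, after a conjugacy, the coefficients of $f$ have height at most $C$ \cite[Lemma 6.32]{Si}. Choose a lift $F$ with $\Res F=1$, and lifts $W_1,\dots,W_N$ of the points of $Y$ which are preperiodic for $F$. All of these are defined over some number field. For each of its places $v$, with normalized weight $n_v$, put
$$\E_v:=-2\log\prod_{i<j}|W_i\wedge W_j|_v,\qquad h_v:=\log^+\|F\|_v+\epsilon_v,$$
where $\epsilon_v$ is $1$ if $v$ is archimedean and $0$ otherwise. At an archimedean place, $\E_v$ is the energy of the corresponding conjugate. We have $\sum n_v\E_v=0$ by the product formula, and $\sum n_vh_v\le C$.

We now use Baker's inequality $\E_v\ge-Ch_vN\log N$ (\cite{Ba}; see also \cite{Ya}), and recall why the constant has this form. Since $\Res F=1$, every bounded orbit of $F$ has norm at most $e^{Ch_v}$. This settles the case $N<d$.

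If $N=d^q$, consider the products $\prod_{j<q}M_j\circ F^j$, where the $M_j$ are monomials of degree $d-1$. They are a basis of the forms of degree $N-1$, over any field in which $\Res F\ne0$. So their determinant in the monomial basis is $\pm1$. Evaluating them at the $W_i$ thus gives a matrix with determinant $\pm\prod_{i<j}W_i\wedge W_j$, whose entries are at most $e^{Cqh_v}$. Hadamard's inequality gives the claim. For general $N$, average over the subsets of $Y$ with $d^q$ elements, where $d^q\le N<d^{q+1}$.

It follows that $\sum n_v\max\{\E_v,0\}\le CN\log N$, and we conclude by Markov's inequality.
\end{proof}

\begin{lemma}\label{L:sep}
Let $\lambda\in U_k$, and let $A\ge n$ be large. If $\E_f(X_{4A})<A^{5/4}$, then \textup{(II$_A$)} holds.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant as before, enlarged by a factor $2$. We first note that, for $x\ne y$, there is a point $y'\ne f(x)$ within $L[x,y]$ of $f(x)$ which is either $f(y)$ or a critical value. Indeed, suppose $f(x)=f(y)$. Then $x$ and $y$ lie in the same component of the preimage of the disk of radius $L[x,y]$ about $f(x)$. So this disk contains a critical value other than its center.

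Suppose (II$_A$) fails at $x$. Applying this remark repeatedly, we see that for $q\le cA^{2/3}$ the point $f^q(x)$ is within $\exp(-A^{2/3}/2)$ of another point of $X_{4A}$. These points $f^q(x)$ are distinct. So in Lemma \ref{L:energy}, with $Y=X_{4A}$ and $r=A^{-1/\alpha}$, the left-hand side is at least $cA^{4/3}$. The right-hand side is at most $CA^{5/4}$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}
A sequence of algebraic points is \emph{generic} if each proper subvariety defined over $\mathbb Q$ contains only finitely many of its terms. The measure $\mu_{\rm bif}$ on $\Sp^\circ$ is finite and non-zero, and we normalize it to have mass $1$. The following is a special case of the equidistribution theorem for families with marked points.

\begin{theorem}[Yuan--Zhang \cite{YZ}; Gauthier {\cite[Theorem 3]{Ga2}}]\label{T:equi}
The Galois orbits of a generic sequence of postcritically finite points of $\Sp^\circ(\overline{\mathbb Q})$ equidistribute to $\mu_{\rm bif}$.
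\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Clearly (3) implies (2). If a center has an equator, the two sides of its preimage contain $d-1$ critical points each, and their orbits stay on their own side. Being balanced is invariant under the Galois action, so (2) implies (1).

Let us prove that (1) implies (3). Fix $A_1$ and $k$ so that Theorem \ref{T:criterion} and Proposition \ref{P:measure} apply, and put $\delta:=\mu_{\rm bif}(G)/3$.

By Lemma \ref{L:arith}, there is $A_2\ge\max\{n,A_1\}$ such that, for every center in $\Sp^\circ$, all but a proportion $\delta$ of its conjugates satisfy
\begin{equation}\label{E:large}
\E_f(Y_A)<A^{5/4}\quad\text{and}\quad\E_f(X_{4A})<A^{5/4}\qquad\text{for all }A\ge A_2.
\end{equation}
Indeed, the bounds $CA^{-1/4}\log A$ are summable over the powers of $2$. We take $A_2$ so large that Lemma \ref{L:sep} applies.

Let $V$ be the set of $\lambda\in U_k$ which satisfy (I$_A$) and (II$^*_A$) for $A_1\le A\le A_2$. It is open and contains $G$, so $\mu_{\rm bif}(V)\ge3\delta$. Consider the centers in $\Sp^\circ$ which have less than a proportion $2\delta$ of their conjugates in $V$. By Theorem \ref{T:equi} they contain no generic sequence. As $\Sp^\circ$ is irreducible, they lie in a proper algebraic subset $Z'$ defined over $\mathbb Q$.

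Let $Z\subset\M_d$ be the union of the closure of the image of $Z'$, the locus of maps with fewer than $m$ critical values, and the locus where some critical value is a critical point. It is a proper algebraic subset.

Let $f\notin Z$ be a balanced center. Numbering its critical points according to their colors and normalizing, we get a balanced center $\lambda\in\Sp^\circ\setminus Z'$. All its conjugates are balanced centers, and a proportion at least $\delta$ of them lie in $V$ and satisfy \eqref{E:large}. By Lemma \ref{L:sep} and Theorem \ref{T:criterion}, these are matings. Finally, every conjugate of $f$ in $\M_d$ comes from the same number of conjugates of $\lambda$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:density}]
The centers with given periods form a finite union of Galois orbits, and they are all balanced. By \cite[\S 6.4]{GOV}, the proportion of them which lie in $Z$ tends to zero as $\min n_i\to\infty$. Apply Theorem \ref{T:main} to each of the other orbits.
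\end{proof}

\end{document}
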